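# The exact existence range for gravitating vortices, and for cosmic strings with antistrings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the existence problem for gravitating vortices in every genus, for every divisor, volume and positive coupling constant. There is an explicit largest coupling. This answers two questions of Álvarez-Cónsul, Garcia-Fernandez, García-Prada and Pingali and disproves their existence conjecture on the sphere. We also give a necessary and sufficient condition for self-dual cosmic strings and antistrings on the sphere in the gauged $O(3)$ sigma model.

## 1. Introduction

Let $\Sigma$ be a compact connected Riemann surface with Euler characteristic $\chi$. Let $\phi\neq0$ be a holomorphic section of a line bundle of degree $N>0$. Write $D$ for its divisor and $m$ for the largest multiplicity in $D$. Given $\alpha,\tau>0$, the *gravitating vortex equations* [1] for a Kähler form $\omega$ of area $V$ and a Hermitian metric $h$ are
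$$
i\Lambda_\omega F_h+\tfrac12(|\phi|_h^2-\tau)=0,\qquad 
K_\omega+\alpha(\tau-\Delta_\omega)(|\phi|_h^2-\tau)=c. \tag{1}
$$
Here $K_\omega$ is the Gauss curvature, $\Delta=\operatorname{div}\operatorname{grad}$, and $c=2\pi(\chi-2\alpha\tau N)/V$. The first equation forces $\tau V>4\pi N$.

An effective real divisor on $\mathbb P^1$ is *stable* if each coefficient is less than half its degree. It is *polystable* if it is stable or consists of two points with equal coefficients.

### Previous results

Assume $\tau V>4\pi N$.

* On $\mathbb P^1$ with $c\ge0$, solutions exist for polystable $D$. This is due to Yang [14] and Garcia-Fernandez–Pingali–Yao [7]. Polystability is necessary for all $\alpha>0$ [4].
* In genus at least two, with $V=2\pi$, solutions exist for $\alpha\tau(\tau-2N)\le-\chi$ [3].
* In positive genus, solutions exist if $2\alpha\tau m<1$ and $\alpha\tau N(8\pi N/\tau-V)<-\chi(V-4\pi N/\tau)$ [4].
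* Solutions are unique if the genus is positive or $D$ has at least three distinct points [4].

The introduction of [3] asks for the largest $\alpha$ for which solutions exist in higher genus, and for effective bounds in genus one. Conjecture 5.5 of [3] asserts that a polystable divisor on $\mathbb P^1$ admits a solution for every $\alpha>0$, unique modulo automorphisms.

### New results

**Theorem A.** *The system (1) has a smooth solution of area $V$ if and only if the following three conditions hold:*

1. *$\tau V>4\pi N$;*
2. *if $\Sigma=\mathbb P^1$, then $D$ is polystable;*
3. *if $c<0$, then*
$$2m\left(\alpha\tau-\sqrt{-\alpha c}\right)<1. \tag{$\star$}$$

*The solution is unique, except that for a two-point divisor on $\mathbb P^1$ it is unique up to the group $\mathbb C^*$ fixing the two points.*

**Corollary.** *Assume conditions 1 and 2, and put $\ell=\tau V/2\pi$. A solution exists if and only if*
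$$
\alpha\tau<\frac{\ell-m\chi+\sqrt{(\ell-m\chi)^2-\ell(\ell-2N)}}{2m(\ell-2N)}.
$$

*Proof.* Put $a=\alpha\tau$. Condition 3 is automatic for $a\le1/(2m)$. For larger $a$ we have $c<0$, and $(\star)$ reads
$$\ell(2am-1)^2-4m^2a(2aN-\chi)<0.$$
The left side is a convex quadratic in $a$ whose larger root is the stated bound. It is negative at $a=1/(2m)$, except for two-point divisors on $\mathbb P^1$, where $1/(2m)$ is the strictly smaller root. ∎

Thus the existence part of [3, Conjecture 5.5] fails for every polystable divisor once $\alpha$ is large. For example, take $\alpha=\tau=1$. Three distinct vortices on the sphere exist exactly when $12\pi<V<32\pi$. One vortex on a torus exists exactly when $4\pi<V<16\pi$.

We treat (1) together with a second model. Let $P,Q$ be disjoint effective divisors, and put
$$D=P+Q,\qquad N=\deg D>0,\qquad n=\deg P-\deg Q.$$
For $a>0$ we seek a conformal metric $g$ of area $2\pi\ell$ and a function $u$ with
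$$
\Delta_gu=\Phi'(u)+4\pi(\delta_P-\delta_Q),\qquad K_g=\kappa+a\,\mathsf e, \tag{2}
$$
where
$$\mathsf e=\Phi''(u)|\nabla u|^2+\Phi'(u)^2,\qquad \kappa=\frac{\chi-2aN}{\ell}.$$

* **Model H:** $\Phi(u)=e^u-u$ and $Q=0$. This is (1), with $e^u=|\phi|_h^2/\tau$, $g=\tau g_\omega$, $a=\alpha\tau$ and $\kappa=c/\tau$.
* **Model S:** $\Phi(u)=2\log(1+e^u)-u$. This is the gauged $O(3)$ sigma model.

For $\kappa=0$, model S gives Yang's self-dual Einstein equations for cosmic strings at $P$ and antistrings at $Q$ [15]. The equation for $u$ in a fixed metric on a compact surface was solved by Sibner–Sibner–Yang [11]. I know of no earlier necessary and sufficient condition for the coupled system on the sphere.

**Theorem B.** *In model S suppose $\kappa\ge0$, that is, $\Sigma=\mathbb P^1$ and $aN\le1$. A solution of area $2\pi\ell$ exists if and only if $\ell>2|n|$ and the real divisor*
$$(\ell-2n)P+(\ell+2n)Q$$
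*is polystable. Uniqueness holds as in Theorem A.*

Here stability depends on the area. For instance, one string and one antistring of different multiplicities exist only for $\ell=2N$. We do not classify model S for $\kappa<0$.

### Method

Álvarez-Cónsul, Garcia-Fernandez and García-Prada [2] couple a metric, a connection and a section of a Kähler fibration through the moment map of an extended gauge group. Our models correspond to the fibres $\mathbb C$ and $\mathbb P^1$. We use their principle that the second variation at a solution is the squared norm of an infinitesimal group action. For model H, the reduced energy and its convexity are due to [4]. We derive the formulas for both models.

There are two new steps. First, we bound the energy below by a one-parameter family of conical K-energies. Second, we concentrate part of the area at one vortex, an analytic version of slope stability [10]. Optimising each construction gives the same threshold $(\star)$.

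## 2. The energy

Identify a metric $g$ with the measure $\mu=dA_g/2\pi$. Let $\mathcal H$ be the space of smooth positive measures of mass $\ell$. The expressions
$$dd^cf=(\Delta_gf)\mu,\qquad \langle f_1,f_2\rangle=\int\nabla f_1\cdot\nabla f_2\,\mu,\qquad\|f\|^2=\langle f,f\rangle$$
do not depend on $g$, and $dd^c\log|z|=\delta_0$.

Let $\nu$ be the probability area measure of a constant curvature metric. Write $\mu=\rho\nu$ and $\bar f=\int f\nu$. Then
$$K_g\mu=\chi\nu-\tfrac12dd^c\log\rho.$$
For a measure $\sigma$, let $G\sigma$ be the mean-zero solution of $-dd^cG\sigma=\sigma-\sigma(\Sigma)\nu$. Put $U_p=G\delta_p$, which is $-\log|z|$ plus a smooth function near $p$. Define $U_B$ for real divisors $B$ by linearity. Set
$$\operatorname{Ent}(\mu)=\int\log\rho\,\mu,\qquad E(\mu)=\int (G\mu)\,\mu=\|G\mu\|^2.$$

Substitute $u=v-2U_P+2U_Q$ and define $\Psi(z,v)=\Phi(u)-2U_D$. In the two models,
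$$\Psi=e^{v}e^{-2U_P}-v\qquad\text{and}\qquad\Psi=2\log\left(e^{-2U_Q}+e^ve^{-2U_P}\right)-v.$$
So $\Psi$ is smooth on $\Sigma\times\mathbb R$ and convex in $v$. The first equation of (2) becomes
$$dd^cv=\Psi_v\,\mu+2n\nu. \tag{3}$$
It implies
$$\mathsf e\,\mu=dd^c[\Psi(\cdot,v)]+2N\nu, \tag{4}$$
so $\mathsf e$ extends smoothly across $D$. The second equation of (2) is then equivalent to
$$\tfrac12\log\rho-\kappa G\mu+a\Psi(\cdot,v)=\text{const}. \tag{5}$$

Integrating (3) shows that $\ell>2|n|$ is necessary. **We assume this from now on.** Then, for each $\mu\in\mathcal H$, equation (3) has a unique smooth solution $v_\mu$. This is the vortex existence theorem, [9] for H and [11] for S. The linearisation of (3) is invertible, so $v_\mu$ depends smoothly on $\mu$. In model H the maximum principle gives $u\le0$, and hence $\bar v_\mu\le0$.

Equations (3) and (5) are the Euler–Lagrange equations of
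$$\mathcal K(\mu,v)=\tfrac12\operatorname{Ent}(\mu)-\tfrac\kappa2E(\mu)+aW(\mu,v),$$
where
$$W(\mu,v)=\tfrac12\|v\|^2+\int\Psi(\cdot,v)\mu+2n\bar v.$$
By convexity, $v_\mu$ minimises $W(\mu,\cdot)$. Solutions are therefore the critical points of the reduced energy $\widehat{\mathcal K}(\mu)=\mathcal K(\mu,v_\mu)$. It splits as
$$\widehat{\mathcal K}=M+aR,\qquad M=\tfrac12\operatorname{Ent}-\frac{\chi}{2\ell}E,\qquad R=\frac N\ell E+W(\mu,v_\mu).$$
Here $M$ is Mabuchi's K-energy.

## 3. The second variation

Let $\mu_t=\mu+dd^c\varphi_t$ be a smooth path in $\mathcal H$. Put $f=\dot\varphi$, $w=\frac d{dt}v_{\mu_t}$ and $\zeta=\ddot\varphi-|\nabla f|^2$. Geodesics are the paths with $\zeta=0$. Write $\nabla_0^2$ for the trace-free Hessian and $J$ for the complex structure.

**Lemma 1.** *We have*
$$M'=\int f\left(\tfrac\chi\ell-K\right)\mu_t,\qquad M''=\int\zeta\left(\tfrac\chi\ell-K\right)\mu_t+\int|\nabla_0^2f|^2\mu_t,$$
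$$R'=\int f\left(\mathsf e-\tfrac{2N}\ell\right)\mu_t,\qquad R''=\int\zeta\left(\mathsf e-\tfrac{2N}\ell\right)\mu_t+q(f),$$
*where*
$$q(f)=\int\Big(|\nabla w-\Phi'\nabla f|^2+\Phi''\big[(w-\nabla u\cdot\nabla f)^2+(\nabla u\cdot J\nabla f)^2\big]\Big)\mu_t\ \ge0.$$

*Proof.* The first derivatives follow by integration by parts, using (4) and the criticality of $v_\mu$. The formula for $M''$ follows from $\frac d{dt}(K\mu_t)=-\frac12dd^c\Delta f$ and Bochner's identity
$$\int\left(\tfrac12(\Delta f)^2-K|\nabla f|^2\right)\mu_t=\int|\nabla^2_0f|^2\mu_t.$$

By (4), $\frac d{dt}(\mathsf e\mu_t)=dd^c(\Phi'w)$. Hence
$$R''=\int\zeta\left(\mathsf e-\tfrac{2N}\ell\right)\mu_t+\int\left(\mathsf e|\nabla f|^2+\Phi'w\Delta f\right)\mu_t.$$
Differentiating (3) gives $\Delta w=\Phi''w+\Phi'\Delta f$, so
$$0=\int\left(|\nabla w|^2+\Phi''w^2+\Phi'w\Delta f\right)\mu_t.$$
Add these two identities. Since $\Phi'(u)w$ is smooth on $\Sigma$,
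$$2\int\Phi'w\Delta f\,\mu_t=-2\int(\Phi'\nabla w+\Phi''w\nabla u)\cdot\nabla f\,\mu_t.$$
Substituting the definition of $\mathsf e$ and completing squares gives $q(f)$. ∎

We use two known results about a pair of points $\mu_0,\mu_1\in\mathcal H$.

* **Chen [6].** They are joined by smooth paths $\varphi_t^\epsilon$ with $\zeta\mu^\epsilon_t=\epsilon\nu$. The densities of $\mu_t^\epsilon$ are uniformly bounded. As $\epsilon\to0$, $\varphi^\epsilon$ converges in $C^1(\Sigma\times[0,1])$ to the weak geodesic $\varphi$.
* **Berman–Berndtsson [5, Theorem 1.1 and §3].** $M$ is convex along the weak geodesic, and $M(\mu_1)-M(\mu_0)\ge\int\dot\varphi_0(\chi/\ell-K_{\mu_0})\mu_0$.

By an *auxiliary functional* we mean $R_1(\mu)=\widetilde R(\lambda\mu)$, where $\lambda>0$ and $\widetilde R$ is the functional $R$ of either model, for any divisors satisfying the area condition at mass $\lambda\ell$. In particular $R$ itself is auxiliary.

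**Proposition 2.** *Let $R_1$ be auxiliary and $\delta\ge0$. Every critical point of $\widehat{\mathcal K}+\delta R_1$ in $\mathcal H$ is a global minimiser.*

*Proof.* Join the critical point $\mu_0$ to any $\mu_1$ by Chen's paths. Since $\mathsf e\ge0$, Lemma 1 gives $R''\ge-2N\epsilon/\ell$. Letting $\epsilon\to0$,
$$R(\mu_1)-R(\mu_0)\ge\int\dot\varphi_0(\mathsf e-2N/\ell)\mu_0.$$
The same argument applies to $R_1$, because scaling by $\lambda$ multiplies $\zeta\mu$ by $\lambda^2$. Add these inequalities, with weights $a$ and $\delta$, to the one for $M$. The right sides sum to zero by criticality. ∎

Call $D$ *rigid* if no nonzero holomorphic vector field vanishes on its support. This means that the genus is positive or that $D$ has at least three distinct points.

**Proposition 3.** *Let $\mu$ be a solution.*

*(a) If $D$ is rigid, then $\mu$ is isolated among solutions in the $C^{1/2}$ topology of densities. Moreover, for each auxiliary $R_1$, the functional $\widehat{\mathcal K}+\delta R_1$ is bounded below for small $\delta>0$.*

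*(b) If $\operatorname{supp}D=\{0,\infty\}\subset\mathbb P^1$, then $\mu$ is rotation invariant.*

*Proof.* At $\mu$, the Hessian of $\widehat{\mathcal K}$ in the direction $dd^cf$ is $\int|\nabla_0^2f|^2\mu+aq(f)$. Suppose it vanishes. Then $\nabla f$ is real holomorphic, and $|\nabla u||\nabla f|=|w|$ off $D$. Since $|\nabla u|\to\infty$ at $D$, the field $\nabla f$ vanishes on $\operatorname{supp}D$.

(a) The Hessian is therefore positive definite. Regard the left side of (5), with $v=v_\mu$, as a map from $C^{1/2}$ densities of mass $\ell$ near $\rho$ to $C^{1/2}/\mathbb R$. Its derivative is the isomorphism $\dot\rho\mapsto\dot\rho/(2\rho)$ plus a compact operator. Elements of its kernel are smooth by elliptic regularity and are null for the Hessian, so they vanish.

The derivative is thus invertible, and $\mu$ is isolated. The implicit function theorem gives a critical point of $\widehat{\mathcal K}+\delta R_1$ for small $\delta$. It is smooth by elliptic regularity, so Proposition 2 applies.

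(b) This is a Matsushima-type argument, as in [2, §3.3]. The group $\mathbb C^*$ takes solutions to solutions. For $\xi\in\operatorname{Lie}\mathbb C^*$, write $L_\xi\mu=dd^cf_\xi$. This direction is null for the Hessian, so $\nabla f_\xi\in\operatorname{Lie}\mathbb C^*$.

The real-linear map $\xi\mapsto\nabla f_\xi$ is not onto: if $\nabla f$ and $J\nabla f$ are both gradients, then $f$ is harmonic and so constant. Hence some $\xi\ne0$ is a Killing field. Its flow is relatively compact, so it generates the rotations. ∎

## 4. Necessity

For $\theta\in[-1,1]$ define
$$B_\theta=2a\big((1-\theta)P+(1+\theta)Q\big).$$
Put $\theta_0=2n/\ell$, $B=B_{\theta_0}=\sum\beta_p\,p$ and $b=\deg B$. Then
$$b=\frac{2a}\ell(N\ell-2n^2)>0,\qquad \ell(\kappa+a\theta_0^2)=\chi-b. \tag{6}$$
The divisor $B$ is a positive multiple of $D$ in model H, and of the divisor of Theorem B in model S.

Given a point $p$, put $h_T=\min(U_p,T)$. As $T\to\infty$, we have $\|h_T\|^2=T+O(1)$ and $\bar h_T=O(1)$.

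### 4.1 Polystability

**Lemma 4.** *Let $\Sigma=\mathbb P^1$ and $p=\{z=0\}\in\operatorname{supp}D$. Let $\mu_T$ be the push-forward of $\mu\in\mathcal H$ under $z\mapsto e^{-T}z$. As $T\to+\infty$,*
$$M(\mu_T)=O(1),\qquad aR(\mu_T)\le\tfrac\ell2(b-2\beta_p)T+O(1).$$

*Proof.* The density of $\mu_T$ is comparable to $e^{2T}(1+|z|^2)^2(1+e^{2T}|z|^2)^{-2}$. Changing variables to $e^Tz$ gives
$$\operatorname{Ent}(\mu_T)=2\ell T+O(1),\qquad E(\mu_T)=\ell^2T+O(1),\qquad\int|U_p-T|\,\mu_T=O(1).$$
Also $\int|U_{p'}|\mu_T=O(1)$ for $p'\ne p$. The claim for $M$ follows.

Let $j$ be the coefficient of $p$ in $P-Q$. Test $W$ with $v=2nh_T+2(j-n)T$. Up to Green functions of the other points of $D$, the corresponding $u$ is
$$2n(h_T-T)-2j(U_p-T).$$
In model H, $u$ is bounded above uniformly in $T$, since $0<j\le n$. Thus in both models $0\le\Phi(u)\le|u|+C$, and $\int\Phi(u)\mu_T=O(1)$. Consequently
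$$W(\mu_T,v)=\big(2n^2-2|j|\ell+4n(j-n)\big)T+O(1),$$
and so
$$R(\mu_T)\le\big(N\ell-2n^2-2(|j|\ell-2jn)\big)T+O(1). \tag{7}$$
Since $\beta_p=\frac{2a}\ell(|j|\ell-2jn)$, this is the claim. ∎

Suppose a solution exists on $\mathbb P^1$. Proposition 2 and Lemma 4 give $2\beta_p\le b$ for every $p$. If $D$ is not rigid, this already says that $B$ is polystable.

If $D$ is rigid, suppose that $2\beta_p=b$ for some $p$. Let $R_1$ be the auxiliary functional of model H for the one-point divisor $p$, with $\lambda\ell>2$. By (7),
$$R_1(\mu_T)\le-(\lambda\ell-2)T+O(1).$$
Hence $\widehat{\mathcal K}+\delta R_1$ is unbounded below for every $\delta>0$, contradicting Proposition 3(a). So $B$ is stable.

This proves the necessity of polystability in both theorems.

### 4.2 The inequality $(\star)$

Consider model H with $k=-\kappa>0$, and suppose a solution exists. Let $p$ have multiplicity $m$. Define
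$$F(x)=(1-2am)x+\tfrac k2x^2+2am^2,\qquad x_*=2m\sqrt{a/k}.$$
Then
$$F(x_*)=x_*\big(1-2m(a-\sqrt{ak})\big),$$
so $(\star)$ says that $F(x_*)>0$. Assume instead that $F(x_*)\le0$. Then
$$x_*\le\frac{2am-1}k=\ell\,\frac{2am-1}{2aN-\chi}<\ell.$$
The last inequality uses $m\le N$ in positive genus and $m\le N/2$ on the sphere.

*The rigid case.* Fix a smooth probability measure supported in a coordinate disc at $p$, and let $\sigma_T$ be its push-forward under $z\mapsto e^{-T}z$. Put
$$\mu_T=x_*\sigma_T+(\ell-x_*)\nu\in\mathcal H.$$
Then $\operatorname{Ent}(\mu_T)=2x_*T+O(1)$ and $E(\mu_T)=x_*^2T+O(1)$. For $v=2mh_T$, the function $u$ is uniformly bounded above, so $\int\Psi\mu_T=-2mx_*T+O(1)$. Therefore
$$M(\mu_T)=s_0T+O(1),\qquad R(\mu_T)\le s_1T+O(1),$$
where
$$s_0=x_*-\frac{\chi x_*^2}{2\ell}>0,\qquad s_1=\frac{Nx_*^2}\ell+2m^2-2mx_*.$$
We have $s_0+as_1=F(x_*)\le0$, so $s_1<0$. Thus $\widehat{\mathcal K}+\delta R$ is unbounded below for every $\delta>0$. This contradicts Proposition 3(a).

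*The two-point case.* By Proposition 3(b) we can write
$$g=\frac{dx^2}{\Theta(x)}+\Theta(x)\,d\vartheta^2,\qquad 0<x<\ell,$$
with $p$ at $x=0$. Here $\Theta>0$ on $(0,\ell)$, $\Theta(0)=0$, $\Theta'(0)=2$ and $K=-\Theta''/2$.

Put $y=\Theta u'$. Then $y'=e^u-1$, $y(0)=2m$, $y'(0)=-1$ and $\mathsf e=(yy')'$. The curvature equation becomes $\frac12(\Theta+ay^2)''=k$. Integrating twice gives
$$\tfrac12(\Theta+ay^2)=F(x).$$
Hence $F(x_*)>0$, a contradiction. This completes the proof of necessity. ∎

## 5. Existence

### 5.1 Comparison with conical K-energies

In both models $\Phi(u)\ge|u|\ge-\theta u$ for $\theta\in[-1,1]$. Since $\int v\mu=\ell\bar v+\langle v,G\mu\rangle$, it follows that
$$W\ge\tfrac12\|v\|^2-\theta\langle v,G\mu\rangle+(2n-\theta\ell)\bar v-\frac1a\int U_{B_\theta}\,\mu. \tag{8}$$
Completing the square gives the main estimate:
$$\mathcal K(\mu,v)\ge\tfrac12\operatorname{Ent}(\mu)-\int U_{B_\theta}\,\mu-\tfrac12(\kappa+a\theta^2)E(\mu)+a(2n-\theta\ell)\bar v. \tag{9}$$

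**Lemma 5.** *Let $A$ be an effective real divisor with all coefficients at most $\beta\in[0,1)$, and let $\gamma<1-\beta$. There are $\epsilon,C>0$ such that, on $\mathcal H$,*
$$\tfrac12\operatorname{Ent}(\mu)-\int U_A\,\mu-\frac\gamma\ell E(\mu)\ge\epsilon\operatorname{Ent}(\mu)-C.$$

*Proof.* Troyanov's Moser–Trudinger inequality [12] states that, for $0<\gamma'<1-\beta$ and $\bar f=0$,
$$\log\int e^{f+2U_A}\nu\le\frac{\|f\|^2}{8\gamma'}+C.$$
Jensen's inequality gives
$$\int(f+2U_A)\mu\le\operatorname{Ent}(\mu)+\ell\log\int e^{f+2U_A}\nu+C.$$
Taking $f=4\gamma'G\mu/\ell$ yields
$$\tfrac12\operatorname{Ent}(\mu)-\int U_A\,\mu\ge\frac{\gamma'}\ell E(\mu)-C.$$
For small $\epsilon$, apply this to $A/(1-2\epsilon)$ with some $\gamma'\ge\gamma/(1-2\epsilon)$, and multiply by $1-2\epsilon$. ∎

### 5.2 The direct method

Let $\mathcal X$ be the set of pairs $(\mu,v)$ such that $\mu\ge0$ has mass $\ell$ and finite entropy, and $v\in H^1$. In model H we also require $u$ to be bounded above.

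**Lemma 6.**

*(a) Let $\mu_i\in\mathcal H$, and suppose $\operatorname{Ent}(\mu_i)$ and $W(\mu_i,v_{\mu_i})$ are bounded above. Then a subsequence of $(\mu_i,v_{\mu_i})$ converges weakly in $L^1\times H^1$ to a point of $\mathcal X$. Along it $E$ converges to its value at the limit, and $\operatorname{Ent}$ and $W$ are lower semicontinuous.*

*(b) $\inf_{\mathcal X}\mathcal K=\inf_{\mathcal H}\widehat{\mathcal K}$.*

*(c) Every minimiser of $\mathcal K$ on $\mathcal X$ is a smooth solution. The $C^1$ norm of its density is controlled by $\operatorname{Ent}(\mu)$, $\|v\|_{H^1}$ and, in model H, $\sup u$.*

*If $\operatorname{supp}D=\{0,\infty\}\subset\mathbb P^1$, the same statements hold within the class of rotation-invariant pairs.*

*Proof.* By Trudinger's inequality [13], $H^1$ embeds compactly in the Orlicz space $\exp L$, which is in duality with $L\log L$. So a set of measures with bounded entropy is relatively compact in $H^{-1}$, as well as weakly in $L^1$. On such a set $\int|U_p|\mu$ is bounded uniformly in $p$.

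We also have $|\Psi|+|\nabla_z\Psi|\le Ce^{|v|}$, and $\Psi_v$ is bounded (in model H, in terms of $\sup u$). Thus $\Psi(\cdot,v)$ is bounded in $H^1$ in terms of $\|v\|_{H^1}$ and, in model H, $\sup u$.

(a) Since $\ell>2|n|$, inequality (8) with $\theta=\pm1$ bounds both $\|v_{\mu_i}\|$ and $|\bar v_{\mu_i}|$. Pass to a subsequence on which $v_{\mu_i}$ converges weakly in $H^1$ and $\mu_i$ converges weakly in $L^1$ and strongly in $H^{-1}$. In model H the bound $u\le0$ persists. Then $\Psi(\cdot,v_{\mu_i})$ converges weakly in $H^1$, so $\int\Psi\mu_i$ and $E(\mu_i)$ converge to their values at the limit. The entropy and the Dirichlet energy are weakly lower semicontinuous.

(b) Given $(\mu,v)\in\mathcal X$, smooth $\mu$ by the heat flow of the reference metric. This gives $\mu_i\in\mathcal H$ with $\operatorname{Ent}(\mu_i)\le\operatorname{Ent}(\mu)$ and $\mu_i\to\mu$ in $H^{-1}$. Hence
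$$\limsup\widehat{\mathcal K}(\mu_i)\le\limsup\mathcal K(\mu_i,v)\le\mathcal K(\mu,v).$$

(c) Varying $v$ by smooth functions gives (3) weakly. So $v=\bar v-G(\Psi_v\mu)$ is bounded, and therefore $-\kappa G\mu+a\Psi$ is bounded.

If $\rho$ vanished on a set of positive measure, moving $\mu$ linearly towards $\ell\nu$ would decrease $\mathcal K$ with initial slope $-\infty$. So $\rho>0$ almost everywhere. The variations $(1+t\eta)\mu$, with $\eta$ bounded and $\int\eta\mu=0$, now give (5). Thus $\log\rho$ is bounded. Elliptic regularity applied to (3) and (5) gives smoothness and the stated bound.

In the invariant case, choose $\nu$ invariant. The heat flow preserves invariance, and by averaging it suffices to use invariant variations. ∎

By Lemma 6, a solution exists as soon as $\widehat{\mathcal K}$ has a minimising sequence of bounded entropy, either in $\mathcal H$ or, for a two-point divisor, in its rotation-invariant part.

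### 5.3 Proof of sufficiency

Assume the conditions of Theorem A or Theorem B.

**Case 1: $b>\chi$.** By (6), $\kappa<-a\theta_0^2$. In particular $\kappa<0$, so we are in model H. Take
$$\theta=\min\big(1,\sqrt{-\kappa/a}\big)>\theta_0.$$
Then $\kappa+a\theta^2\le0$. Since $\bar v_\mu\le0$, also $(2n-\theta\ell)\bar v_\mu\ge0$. So (9) gives
$$\widehat{\mathcal K}(\mu)\ge\tfrac12\operatorname{Ent}(\mu)-\int U_{B_\theta}\,\mu.$$
The largest coefficient of $B_\theta$ is $2am(1-\theta)$, which is less than $1$ by $(\star)$. Lemma 5 with $\gamma=0$ bounds the entropy of minimising sequences.

In the remaining cases $0<b\le\chi$, so $\Sigma=\mathbb P^1$ and $B$ is polystable. Taking $\theta=\theta_0$ in (9) gives
$$\widehat{\mathcal K}(\mu)\ge\tfrac12\operatorname{Ent}(\mu)-\int U_B\,\mu-\frac{1-b/2}\ell E(\mu). \tag{10}$$

**Case 2: $b\le2$ and $B$ is stable.** The largest coefficient $\beta$ of $B$ satisfies $\beta<b/2\le1$. Lemma 5 applies to (10) with $\gamma=1-b/2$.

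**Case 3: $b<2$ and $B=\beta([0]+[\infty])$.** Here $\beta=b/2<1$. We work with rotation-invariant measures. For such a metric the generator of dilations is a gradient field, so the dilation orbit $\mu_T$, $T\in\mathbb R$, is a smooth geodesic. Along it $\widehat{\mathcal K}$ is convex by Lemma 1. It is also bounded above, by Lemma 4 applied at $0$ and at $\infty$. Hence it is constant.

We may therefore choose a minimising sequence with mass $\ell/2$ in the unit disc. The mean of $-\log|z-z'|$ over $|z'|=r$ is $-\log\max(|z|,r)$. For such measures this gives
$$G\mu\le\tfrac\ell2(U_0+U_\infty)+C.$$
Substituting in (10),
$$\widehat{\mathcal K}(\mu)\ge\tfrac12\operatorname{Ent}(\mu)-\frac{1+\beta}2\int(U_0+U_\infty)\mu-C.$$
Lemma 5 applies with $\gamma=0$.

**Case 4: $b=2$ and $B=[0]+[\infty]$.** By (6), $\kappa=-a\theta_0^2$. In model H the left side of $(\star)$ would equal $2am(1-\theta_0)=1$, so this case is excluded.

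In model S, the assumption $\kappa\ge0$ forces $\kappa=n=0$. We may then write $P=m[0]$ and $Q=m[\infty]$, with $2am=1$. Put $s=\log|z|$. For $0<\lambda<\lambda_0:=4am^2e^{2a\Phi(0)}$, define $u(s)$ and $g$ by
$$u'=\Big(4m^2-\frac\lambda ae^{-2a\Phi(u)}\Big)^{1/2},\qquad u(0)=0,\qquad g=\lambda e^{-2a\Phi(u)}\frac{|dz|^2}{|z|^2}.$$
On $\mathbb C^*$ we have $\Delta_gu=\Phi'(u)$ and $K_g=a\Delta_g\Phi(u)=a\mathsf e$.

The function $u-2ms$ is bounded and $2am=1$, so $v$ and $\log\rho$ are bounded. The singularities at $0$ and $\infty$ in (3) and (5) are therefore removable. The mass is
$$\ell(\lambda)=\int_{\mathbb R}\frac{\lambda e^{-2a\Phi(u)}\,du}{\big(4m^2-\frac\lambda ae^{-2a\Phi(u)}\big)^{1/2}}.$$
It is continuous and tends to $0$ as $\lambda\to0$. It tends to $\infty$ as $\lambda\to\lambda_0$, because $\Phi$ has a nondegenerate minimum at $0$. So every area occurs. ∎

## 6. Uniqueness

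Let $\mu_0,\mu_1\in\mathcal H$ be solutions. Both minimise $\widehat{\mathcal K}$, by Proposition 2.

Suppose $D$ is rigid. Along Chen's paths,
$$R(\mu_t^\epsilon)\le(1-t)R(\mu_0)+tR(\mu_1)+C\epsilon,$$
and the densities are uniformly bounded. Let $\mu_t$ be the weak geodesic. By Lemma 6(a) there are functions $v_t$, bounded in $H^1$ uniformly in $t$ and with $u\le0$ in model H, such that
$$\tfrac N\ell E(\mu_t)+W(\mu_t,v_t)\le(1-t)R(\mu_0)+tR(\mu_1).$$
By the convexity of $M$ and Lemma 6(b), each pair $(\mu_t,v_t)$ minimises $\mathcal K$ on $\mathcal X$. By Lemma 6(c) these pairs are smooth solutions, with densities uniformly bounded in $C^1$. The weakly continuous path $\mu_t$ is therefore continuous in $C^{1/2}$. By Proposition 3(a) it is constant.

Suppose $D$ is not rigid. By §4.1 its support is two points, and by Proposition 3(b) both metrics are rotation invariant. Such metrics are joined by a smooth geodesic, obtained by interpolating the Legendre transforms of their potentials [8]. Along it $\widehat{\mathcal K}$ is convex and minimal at both ends, hence constant. Lemma 1 then gives $\nabla\dot\varphi_t\in\operatorname{Lie}\mathbb C^*$ for every $t$. Since $\dot\mu_t=L_{\nabla\dot\varphi_t}\mu_t$, the two metrics differ by an element of $\mathbb C^*$.

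In both cases $u$ is determined by the metric. This completes the proofs of Theorems A and B. ∎
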